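# Non-uniqueness of finite-energy solutions for a model of amorphous thin-film growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the one-dimensional surface growth equation without any forcing and show that its weak solutions are not unique. For every $\sigma<1/2$, uniqueness fails for a dense set of initial conditions in $H^\sigma$, even among solutions that are smooth for positive times, satisfy the energy equality and obey the scale-invariant gradient bound. The exponent $1/2$ is sharp.

## 1 Introduction

This paper proves that the weak solutions of
$$\partial_t h=-\partial_x^4h-\partial_x^2(\partial_xh)^2 \tag{1.1}$$
are not determined by their initial condition. Here $h$ is real-valued, $x\in[0,L]$, and the boundary conditions are periodic or of Neumann type.

Equation (1.1) is the principal part of a model for the height of a growing amorphous film [RM+00]. It has a global weak solution for every initial condition in $L^2$ [BGR02, SW05]. Blömker and Hairer [BH04] pointed out that uniqueness is unknown even without noise. For this reason they had to construct stationary solutions of the stochastic equation without a Markov semigroup, and [BFR09] later resorted to a selection principle.

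Blömker and Romito proved local uniqueness among weak solutions for data in $H^{1/2}$ [BR09], and well-posedness for small data in the largest critical space [BR12]. There is also a partial regularity theory [OR19, BOS21, CLW26] parallel to that of the Navier–Stokes equations. For large data in the energy space the question has remained open.

For the Navier–Stokes equations, Jia and Šverák [JS15] showed how unstable self-similar solutions lead to non-uniqueness. This was realized with a force in [ABC22], and without one, by computer assistance, in [HWY25]. Constructions that pass information through infinitely many scales appear in [P24, CP25, HQSZ26]. We borrow both general ideas, but the mechanism is specific to (1.1), and no computer is used.

The mechanism is as follows. On a steep slope, short waves obey a dispersive equation and are modulationally unstable in the sense of Benjamin and Feir [BF67]. A wave train on the wall of a deep valley therefore amplifies a perturbation by an arbitrarily large power of the steepness. Small copies of the whole valley can in turn supply the perturbation for a larger one, and iterating this brings a difference up from scale zero.

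Without a force to steer the solution, two things need proof: the valley must heal without becoming singular, and it must remember the amplified signal while doing so.

**Remark 1.1.** On the line, $\int h\,dx$ and $\int xh\,dx$ are conserved. A small copy therefore acts on larger scales through the final value of $\frac12\int x^2h\,dx$. This number carries the signal.

We do not decide whether smooth solutions can blow up, and we do not treat the noise or the second-order term of [BH04].

Section 2 states the main result. Section 3 deduces it from the existence of very sensitive pairs of smooth solutions. These are constructed in Sections 4 to 6, which treat the valley, its memory and the wave train. Section 7 collects the parabolic estimates used throughout.

## 2 Notation and formulation of the main result

A *weak solution* of (1.1) is a distributional solution in $L^\infty(0,T;L^2)\cap L^2(0,T;H^2)$ with
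$$\|h(t)\|_2^2+2\int_0^t\|\partial_x^2h\|_2^2\,ds\le\|h_0\|_2^2 .$$
Neumann solutions are identified with even $2L$-periodic ones. Our main result is

**Theorem 2.1.** *Let $L>0$, $0<\sigma<1/2$ and $n\ge2$, and take periodic or Neumann boundary conditions. For a dense set of $h_0\in H^\sigma$, there are $T>0$ and $n$ distinct weak solutions of (1.1) on $[0,T]$ with initial condition $h_0$. They belong to $C([0,T],L^2)$, are smooth for $t>0$, satisfy the energy equality, and obey*
$$\sup_{0<t\le T}t^{1/4}\|\partial_xh(t)\|_\infty<\infty .$$

Each of them continues to a global weak solution. By [BR09], there is no such branching at $t=0$ for data in $H^{1/2}$. The last bound defines the solution class of [BR12], so the smallness assumption there cannot be removed.

Almost all the work is done on the real line. We write $h=F''$ and call $u=F'''$ the *slope*. Then (1.1) follows from
$$F_t+F''''+(F''')^2=0, \tag{2.1}$$
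which is invariant under $F\mapsto F_\rho(t,x)=\rho^2F(t/\rho^4,x/\rho)$. We denote by $S_a(t,s)$ the propagator of
$$W_t+W''''+aW'''=0 . \tag{2.2}$$
The difference of two solutions solves (2.2) with $a=u_1+u_2$, and the linearization has $a=2u$.

For solutions that decay as in Lemma 7.3(c), put
$$Q(F)=\lim_{t\to\infty}\int F(t)=\int F(s)-\int_s^\infty\!\!\int u^2 .$$
Note that $Q(F_\rho)=\rho^3Q(F)$. Define the *sensitivity* $\psi(s)\in L^\infty$ of $F$ by $\int\psi(s)W=\lim_{t\to\infty}\int S_{2u}(t,s)W$. It solves the adjoint equation
$$\psi_t=\psi''''-2(u\psi)'''. \tag{2.3}$$
If $F+W$ is a second decaying solution, Duhamel's formula gives
$$Q(F+W)-Q(F)=\int\psi(s)W(s)-\int_s^\infty\!\!\int\psi\,(W''')^2 . \tag{2.4}$$

Throughout, $\langle x\rangle=(1+x^2)^{1/2}$, and $\zeta$ is a smooth even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. *Negligible* means smaller than every power of the small parameter at hand. The exponent $\sigma$ is fixed.

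## 3 Proof of the main result

**Definition 3.1.** A *splitting* is a pair of sequences $h_n^\pm$ of solutions on $[0,T]\times\mathbb R$, each having smooth data with bounded slope, such that for some $B$:

1. $t^{1/4}|u_n^\pm|\le B$, and $|u_n^\pm(0,x)|\le B$ for $|x|\ge B$;
2. $h_n^\pm(0)$ is bounded in $H^\sigma_{\rm loc}$, and $h_n^+(0)-h_n^-(0)\to0$ in $L^2_{\rm loc}$;
3. $u_n^+-u_n^-$ fails to tend to zero at some point with $t>0$.

**Lemma 3.2.** *If there is a splitting, Theorem 2.1 holds.*

*Proof.* Along a subsequence, the slopes converge for $t>0$ to two different limits. By uniqueness for bounded slopes, these differ at arbitrarily small times, so we may take $T$ small.

Multiply the data by $\zeta(x/D)$. For $|x|\ge D/8$ the new slopes are bounded uniformly in $n$ and in large $D$. Patching (see the end of Lemma 7.2) shows that for large $D$ we still have a splitting. So we may assume that the data have a common compact support.

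Smooth periodic functions that are constant on some interval are dense in $H^\sigma$. To such a function add $k$ disjoint translates of $h_n^\pm(0,x/\rho)$ inside that interval, choosing the sign separately for each. In the Neumann case add the mirror images too. This changes the function by $O(\rho^{1/2-\sigma})$ in $H^\sigma$.

For small $\rho$, patching gives solutions on $[0,\rho^4T]$ with $t^{1/4}|u|$ bounded uniformly in $n$. Near each translate their slopes are as close as we like to the rescaled $u^\pm_n$. Letting $n\to\infty$ gives $2^k$ distinct solutions, smooth for $t>0$, with the same initial condition.

The data converge strongly in $L^2$, so the limits are weak solutions. Weak continuity and the energy inequality give strong continuity at $t=0$, and hence the energy equality. ∎

The main step is the following result, whose proof is postponed to Sections 4 to 6. Put $\|W\|_*=\|\langle x\rangle^2W\|_2+\|W'''\|_\infty$.

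**Theorem 3.3.** *Assume that there is no splitting. For every $K$ there are $K'$ and arbitrarily large $M$ for which there exist two solutions $P^\pm$ of (2.1), and numbers $Q^\pm$ with $|Q^+-Q^-|\ge1/M$, such that:*

*(a) $P^\pm(0)\in C_c^\infty([-M,M])$ and $\|P^+(0)-P^-(0)\|_1\le M^{-K}$. For $t\le1$, the slopes and each of their derivatives are bounded uniformly in $M$.*

*(b) Every solution with $\|F(1)-P^\pm(1)\|_*\le M^{-K'}$ is global and satisfies, for $t\ge1$,*
$$\|F(t)\|_1\le M,\qquad\|u(t)\|_\infty\le M/t,\qquad\Big|\int F(t)-Q^\pm\Big|\le M^{-2}+Mt^{-3/4}.$$

*Proof of Theorem 2.1.* We assume that there is no splitting and construct one. Let $\varepsilon=\min\{\frac1{100},\frac13(\frac12-\sigma)\}$ and apply Theorem 3.3 with $K=400/\varepsilon$. Fix a multiple $J$ of $4$ with $J>K'+4$, take $M$ large, and set
$$\rho=M^{-K/4},\qquad t_1=\rho^{18/5},\qquad r=\rho^{4/5},\qquad d=\rho^\varepsilon=M^{-100}.$$
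Thus $M\rho\ll t_1^{1/4}\ll r\ll d$.

Call a pair of solutions $F^\pm$ *admissible* if their data are smooth and supported in $[-2M,2M]$, and
$$\|F^\pm(1)-P^\pm(1)\|_*\le M^{-K'},\qquad t^{1/4}\|u^\pm(t)\|_\infty\le2M-\min(t,1). \tag{3.1}$$
The pair $P^\pm$ is admissible. From any admissible pair we build another one, $\tilde F^\pm$.

*Step 1: the data.* Let $x_i$ be the $N\le d^{-2}$ points of $d\mathbb Z\cap[-M,M]$. Replace $P^-(0)$ by its second-order Taylor polynomial on $|x-x_i|\le8r$, leaving it unchanged outside the intervals $|x-x_i|\le16r$. This costs $O(Nr^4)$ in $L^1$ and keeps the slope bounded.

Add $\sum_i\rho^3(c_i-Q^+-Q^-)\chi_i$, where $\chi_i$ is a bump of integral one at scale $r$, supported in $x_i+[9r,16r]$. Call the result $\bar F(0)$. Its slope is at most $\rho^{-1/4}$ and vanishes for $|x-x_i|\le8r$. With $\rho_i^3=\rho^3(1+s_i)$, define
$$\tilde F^\pm(0,x)=\bar F(0,x)+\sum_i\big[F^\pm_{\rho_i}(0,x-x_i+3r)+F^\mp_\rho(0,x-x_i-3r)\big].$$
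The parameters $|c_i|\le M$ and $|s_i|\le\frac12$ are the same for both signs.

Fix a sign and write $W=\tilde F^\pm-P^\pm$. We use the norms
$$\|W\|_{(t)}=\int\omega_t|W|,\qquad\omega_t(x)=\big(1+\operatorname{dist}(x,[-M,M])/\lambda_t\big)^J,\qquad\lambda_t=t^{1/4}+d .$$

*Step 2: up to time $t_1$.* The initial slopes of the constituents have supports more than $2r$ apart, and $r/t_1^{1/4}\gg M^4$. So patching applies. At each point, $t^{1/4}\tilde u$ differs from the same quantity for one constituent by at most $CMe^{-cr/t^{1/4}}\le t$. Since $\min(t/\rho_i^4,1)\ge2t$, the second bound in (3.1) holds for $t\le t_1$.

The difference between $\tilde F^\pm$ and the sum of the separately evolved constituents solves $Z_t+Z''''=\sum_ku_k^2-\tilde u^2$, so it is negligible by Lemma 7.2. Likewise each copy is negligible at distance $r$ from its center.

For $t\in[t_1/2,t_1]$ the copies have reached their own time $t/\rho_i^4\gg M^4$, so (b) describes them. Lemma 7.1 applies to $\bar F-P^\pm$, and under that evolution each $\chi_i$ changes by $O(t_1/r^4)=O(\rho^{2/5})$. Hence, for these $t$,
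$$\|W(t)\|_{(t)}\le\epsilon_1:=\rho^3d^{-3},\qquad\|W'''(t)\|_\infty\le\tfrac12t^{-1/4}.$$
Moreover $W(t_1)=\sum_iw_i+O(\rho^{3.1})$ in $\|\cdot\|_{(t_1)}$, where $w_i$ is supported within $16r$ of $x_i$ and
$$\|w_i\|_1\le CM\rho^3,\qquad\int w_i=\rho^3\big(c_i+s_iQ^\pm+O(M^{-2})\big). \tag{3.2}$$

*Step 3: up to time $1$.* The function $W$ solves the linearization at $P^\pm$ with source $-(W''')^2$. As long as $\|W(t)\|_{(t)}\le C\epsilon_1$ and $\|W'''(t)\|_\infty\le t^{-1/4}$, Lemma 7.1 on $[t/2,t]$ gives
$$\|W'''(t)\|_\infty\le Ct^{-1}\|W(t/2)\|_1,\qquad\|(W''')^2(t)\|_{(t)}\le C\epsilon_1t^{-7/4}\|W(t/2)\|_1 . \tag{3.3}$$
Since $\epsilon_1t_1^{-3/4}\le\rho^{0.27}$, these bounds propagate to $t=1$, and
$$\int_{t_1}^1\|(W''')^2\|_{(s)}\,ds\le\rho^{3.2}. \tag{3.4}$$
In particular the second bound in (3.1) holds for $t\le1$.

*Step 4: choice of the parameters.* Let $d^4\le t\le1$, and let $\varphi$ solve (2.3) for $P^\pm$ on $[0,t]$ with $\|\varphi(t)\|_\infty\le1$. By (a), $|\varphi|\le C$, and $|\partial_x^k\varphi|\le C_kt^{-k/4}$ on $[0,t/2]$.

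We approximate $\varphi(s,x)$ by the values $\varphi(0,x_i)$ in three operations.

- Take the Taylor polynomial in $s$ of degree $J/4-1$.
- Convert its time derivatives into space derivatives using (2.3).
- Replace $\varphi(0,\cdot)$ by its Lagrange interpolant at $J$ grid points of spacing comparable to $\lambda_s$, one of which is the grid point nearest to $x$.

This defines coefficients $\ell_i(s,x)$ for all $s\le1$, independent of $\varphi$ and $t$, with $\sum_i|\ell_i|\le C\omega_s(x)$. The two remainder formulas give
$$\Big|\varphi(s,x)-\sum_i\ell_i(s,x)\varphi(0,x_i)\Big|\le C\omega_s(x)\,(\lambda_s/t^{1/4})^J,\qquad s\le t/2 . \tag{3.5}$$
Also $\ell_j(t_1,x)=\delta_{ij}+O(r/d)$ for $|x-x_i|\le16r$. Put
$$q_i^\pm=\int\ell_i(t_1)W(t_1)-\int_{t_1}^1\!\int\ell_i\,(W''')^2 .$$
These numbers depend continuously on the parameters. By (3.2) and (3.4),
$$\rho^{-3}q_i^\pm=c_i+s_iQ^\pm+O(M^{-2}).$$
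Since $|Q^+-Q^-|\ge1/M$ and $|Q^\pm|\le2M$, solving for the linear terms gives $s_i=O(1/M)$ and $c_i=O(1)$. By Brouwer's theorem we can choose the parameters so that every $q_i^\pm$ vanishes.

Now test the equation for $W$ with $\varphi$ and subtract $\sum_iq_i^\pm\varphi(0,x_i)=0$. By (3.5),
$$\|W(t)\|_1\le C\epsilon_1(d/t^{1/4})^J+C\int_{t_1}^1\min(1,\lambda_s/t^{1/4})^J\,\|(W''')^2\|_{(s)}\,ds .$$
Let $\Sigma=\sup_{d^4\le t\le1}t^{J/4}\|W(t)\|_1$. Using (3.4) for $s\le2d^4$ and (3.3) for $s\ge2d^4$, we get
$$\Sigma\le C\epsilon_1d^J+C\epsilon_1d^{-3}\Sigma ,$$
so $\Sigma\le d^J$. Lemma 7.1 and $\|W(1)\|_{(1)}\le1$ now give $\|W(1)\|_*\le CM^2d^{J/2}\le M^{-K'}$. By (b), the new pair is admissible.

*Step 5: iteration.* Rescaling by $\rho<1$ multiplies the $H^\sigma$ norm of $h$ by at most $\rho^{1/2-\sigma}$, and $2N(2\rho)^{1/2-\sigma}\le\frac12$. At $t=0$ we therefore have
$$\|\tilde h^+-\tilde h^-\|_{H^\sigma}\le\tfrac12\|h^+-h^-\|_{H^\sigma},\qquad\max_\pm\|\tilde h^\pm\|_{H^\sigma}\le C(M)+\tfrac12\max_\pm\|h^\pm\|_{H^\sigma}.$$
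Iteration gives admissible pairs $F_n^\pm$ with properties 1 and 2 of Definition 3.1.

At $T=M^4$, (b) gives $|\int(F_n^+-F_n^-)(T)|\ge1/(2M)$, whereas $\int(F_n^+-F_n^-)(0)\to0$. So $\int_0^T\!\int[(u_n^+)^2-(u_n^-)^2]$ does not tend to zero. By Lemma 7.2 the integrand is dominated by $Ct^{-1/2}e^{-c|x|}$, so property 3 holds too.

This contradicts our assumption. Hence a splitting exists, and Lemma 3.2 applies. ∎

## 4 The valley

Let $0<m\le10^{-3}$ and $\beta=1/(4+m)$. We solve (2.1) with the even initial condition
$$F_0^v=-\frac{|x|^{2-m}}{m(1-m)(2-m)},$$
whose slope is $\operatorname{sgn}(x)|x|^{-1-m}$. Setting $F=t^{(2-m)\beta}f(\tau,y)$ with $\tau=\log t$, $y=x/t^\beta$ and $\mu=t^{m\beta}$, we obtain
$$f_\tau+(2-m)\beta f-\beta yf'+\mu f''''+(f''')^2=0 . \tag{4.1}$$
Constants are uniform in $m$ unless $m$ is said to be fixed. We write $S^k$ for the smooth functions on $[0,\infty)$ whose $j$th derivative is $O(\langle y\rangle^{k-j})$ for all $j$.

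**Lemma 4.1.** *For $\mu=0$, equation (4.1) has a stationary solution $f_0$ on $[0,\infty)$ with $f_0'(0)=0$. At infinity it is asymptotic to $F_0^v$, together with three derivatives. Its slope $U=f_0'''$ is non-increasing and satisfies $U'(0)=0$, $U\in S^{-1-m}$ and $U\asymp\langle y\rangle^{-1-m}$.*

*Proof.* We solve for $V=U^2$ the problem
$$-V''+\beta y\sqrt V=\beta m\int_y^\infty\!\sqrt V,\qquad V'(0)=0 .$$
Substitution shows that $U=(y^{-1-m}-16y^{-3})_+$ gives a subsolution. A larger supersolution is
$$V=81-\tfrac12y^2\ \text{ on }[0,2],\qquad V=83-2y\ \text{ on }[2,41],\qquad V=(y-40)^{-2-2m}\ \text{ on }[41,\infty).$$
The left side obeys the comparison principle and the right side increases with $V$. Monotone iteration therefore gives a solution between the two. It is positive, since $V''<0$ at any zero.

The derivative solves
$$(-\partial^2+\mathfrak a)V'=-\beta(1+m)U,\qquad\mathfrak a=\beta y/(2U).$$
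The maximum principle gives $V'\le0$ and $V'=O(y^{-3-2m})$. Differentiating repeatedly gives the symbol bounds in the same way. Finally define
$$f_0''=-\int_y^\infty U,\qquad(1-m)f_0'=yf_0''-V'/\beta,\qquad(2-m)f_0=yf_0'-V/\beta .$$
The equation for $V$ makes these three definitions consistent, and the last one is (4.1). ∎

Let $\mathcal L_\lambda f=2Uf'''-\beta yf'+\lambda f$.

**Lemma 4.2.** *(a) There are $\lambda_*<0$ and a Schwartz function $E\ne0$ on $[0,\infty)$ with $\mathcal L_{\lambda_*}E=0$ and $E'(0)=0$. For $\lambda>\lambda_*$ and Schwartz $g$, the equation $\mathcal L_\lambda f=g$ has a Schwartz solution with any prescribed $f'(0)$.*

*(b) For $\lambda\ge0$ the same solvability holds in $S^{-2}$, with bounds uniform in $m$ and locally uniform in $\lambda$.*

*Proof.* We may take $f'(0)=0$. The equation then reads $(1+\lambda\mathcal K)f=\mathcal Kg$, where
$$\mathcal Kg(y)=\int_y^\infty(-\partial^2+\mathfrak a)^{-1}\frac g{2U},$$
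with a Dirichlet condition at $0$.

On continuous functions that are $o(y^{-\kappa})$, the barrier $2\beta^{-1}y^{-\kappa-1}$ for large $y$ shows that $\mathcal K$ is compact up to an operator of norm at most $2/(\beta\kappa)$. So $1+\lambda\mathcal K$ is Fredholm of index zero for $|\lambda|<\beta\kappa/2$, and invertible off a discrete set. These spaces are densely nested, so the kernel does not depend on $\kappa$. Each derivative costs a fixed power of $y$ by the equation, so the kernel consists of Schwartz functions.

Multiplying the equation by $\phi_0f$, where $\phi_0=y/U$, gives
$$3\int f'^2+\int\big(\lambda\phi_0+\tfrac\beta2(y\phi_0)'\big)f^2=\int\phi_0gf . \tag{4.2}$$
So there is no kernel for $\lambda\ge0$.

On functions that are $o(e^{-y})$, the barrier $Ce^{-y}/y$ shows that $\mathcal K$ is compact. It is positive, and $\mathcal Kg\ge cg$ for a non-negative bump $g$. By the Krein–Rutman theorem its spectral radius is a positive eigenvalue. So some $\lambda<0$ has a kernel. Taking the largest such $\lambda$ proves (a).

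For (b), solve $-\beta yf'+\lambda f=g$ for large $y$ by integrating from infinity. This preserves the symbol order, and the error $2Uf'''$ gains four orders. Finitely many such steps reduce the problem to $g=o(y^{-\kappa})$ with $\kappa$ arbitrarily large. Uniform bounds follow from (4.2) on compact sets and from the barrier at infinity. ∎

We now add the viscous layer at $y=0$ by matched expansions, as in [GX92]. Put $b=U(0)$ and, for $y\ge0$,
$$f^{[n]}=\sum_{j\le n}\mu^jf_j(y)+\sum_{j\le n}\mu^{j+3}B_j(y/\mu),\qquad B_0'''(z)=b\tanh(bz)-b .$$
The terms with $j\ge1$ are determined successively, with $B_{-1}=0$.

- The function $f_j\in S^{-2}$ solves
$$\mathcal L_{(2-m+jm)\beta}f_j=-f_{j-1}''''-\sum_{0<i<j}f_i'''f_{j-i}''',\qquad f_j'(0)=-B_{j-2}'(0).$$
- The function $w=B_j'''$ solves $w'+2b\tanh(bz)w=g_j$ with $w(0)=-f_j'''(0)$. Here $g_j$ collects the remaining layer terms of order $\mu^j$, after Taylor expansion of the $f_i$ at $0$. It is already known and decays exponentially, and so do $w$ and $B_j$.

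We remove the defect $O(\mu^{n+1})$ in the first derivative at $0$ by a multiple of $y\zeta(y)$, and extend evenly. Then $f^{[n]}\in C^{4,1}$ solves (4.1) up to $O(\mu^{n+1}\langle y\rangle^{-2})$. Write $U^{\rm app}=(f^{[20]})'''$.

The next estimate is of Kato smoothing type, with a weight adapted to the layer. Let
$$\Phi(z)=2\cosh^2z\int_z^\infty\frac{s\,ds}{\cosh^2s}.$$
This function is even, and $\Phi\tanh z-\Phi'/2=z$. For $z\ge0$ and $q=e^{-2z}$,
$$\Phi'=(1-q^2)\frac{\log(1+q)}q-2qz\ge0,\qquad\Phi''=2(1+q^2)\frac{\log(1+q)}q+4qz-2<3 .$$
Also $\Phi-|z|-\frac12$ decays exponentially. For an integer $k\ge0$ put
$$\omega=\langle y\rangle^{2k},\qquad\phi=\frac{\mu\,\Phi(by/\mu)}{b\,U(|y|)}\,\omega,\qquad\mathcal D=\mu\int\phi\Psi''^2+\int\omega\Psi'^2 .$$

**Lemma 4.3.** *Suppose that*
$$\Psi_\tau+(2-m)\beta\Psi-\beta y\Psi'+\mu\Psi''''+2(U^{\rm app}+\tilde U)\Psi'''=g,$$
*with $|\tilde U|+|\tilde U'|\le\mu^5$ on the support of $\Psi$. For $\mu\le\mu_0(k)$,*
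$$\frac12\frac d{d\tau}\int\phi\Psi^2+\frac12\mathcal D\le-\int\Big(\frac12+\frac{\beta ky^2}{1+y^2}\Big)\phi\Psi^2+\int(y\omega)'''\Psi^2+\int\phi g\Psi . \tag{4.3}$$

*Proof.* Let $\chi=U^{\rm app}\phi-\frac\mu2\phi'$. For $\tilde U=g=0$, integration by parts gives
$$\frac12\frac d{d\tau}\int\phi\Psi^2=\int\Big[\frac{\phi_\tau}2-(2-m)\beta\phi-\frac\beta2(y\phi)'+\chi'''\Big]\Psi^2-\int\Big(3\chi'-\frac\mu2\phi''\Big)\Psi'^2-\mu\int\phi\Psi''^2 .$$
Since $\Phi$ increases and $U$ decreases, $\phi_\tau\le m\beta\phi$ and $y\phi'/\phi\ge y\omega'/\omega$. So the first three terms in the bracket are at most $-\big(\frac35+\frac{\beta ky^2}{1+y^2}\big)\phi$.

We have $U^{\rm app}=U(|y|)\tanh(by/\mu)+O(\mu)$, and derivatives of the error cost $1/\mu$ only in the layer. Using the equation for $\Phi$ and $U'(0)=0$, we find $\chi=y\omega+\tilde\chi$ with
$$|\tilde\chi'|\le C\mu\omega\langle y\rangle^m,\qquad|\tilde\chi''|\le C(e^{-c|y|/\mu}+\mu\omega),\qquad\mu\phi''\le3\omega+C\mu\omega\langle y\rangle^m .$$
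In particular $3\chi'-\frac\mu2\phi''\ge\frac32\omega-C\mu\omega\langle y\rangle^m$.

Let $\mathcal N=\mathcal D+\int\phi\Psi^2$. Since $\phi\asymp\omega|y|^{2+m}$ for $|y|\ge1$, interpolation gives
$$\int\omega\Psi^2+\|\Psi\|_\infty^2\le C\mathcal N,\qquad\int\omega\langle y\rangle^{2+m}\Psi'^2\le C\mu^{-1/2}\mathcal N .$$
Hence both $\mu\int\omega\langle y\rangle^m\Psi'^2$ and $\int\tilde\chi'''\Psi^2=-2\int\tilde\chi''\Psi\Psi'$ are $O(\mu^{1/2}\mathcal N)$. So is the contribution $2\int(\phi\tilde U\Psi)'\Psi''$ of $\tilde U$, because $|\phi'|\le C\phi/\mu$. All three are absorbed. ∎

**Proposition 4.4.** *There is an even solution $F^v$ with initial condition $F_0^v$, defined while $\mu\le\mu_0$, with $|f'''|\le C$. For fixed $m$ and all $n\ge20$, $(f-f^{[n]})'''=O(\mu^{n-4})$ as $t\to0$.*

*Proof.* Start from $f^{[n]}$ at a time $\tau_0$, and apply (4.3) with $k=0$ to $\Psi=f-f^{[n]}$. As long as $\|\Psi'''\|_{C^1}\le\mu^6$, it gives $\int\phi\Psi^2\le C\mu^{2n}$.

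Lemma 7.1, on time intervals of length $\mu^3$, then gives $\|\Psi'''\|_\infty\le C\mu^{n-4}$ and $\|\Psi^{(5)}\|_\infty\le C\mu^{-2}$. Interpolation closes the bootstrap. Now let $\tau_0\to-\infty$. The limits for different $n$ coincide, since their difference is bounded as $\tau\to-\infty$ and decays by (4.3). ∎

For fixed $m$, it follows that $F^v(t)\to F_0^v$ in $C^3$ locally away from $x=0$. By interpolation, all derivatives of $f'''$ are bounded on compact subsets of $\{y\ne0\}$.

To continue $F^v$ beyond $\mu_0$ we compare it with self-similar solutions.

**Lemma 4.5.** *For each $A\ge0$, equation (1.1) has an even solution with slope $t^{-1/4}U_A(x/t^{1/4})$, where $U_A=A/y+O(y^{-2})$. The norm $\|U_A\|_\infty$ is bounded locally in $A$, and we can take $U_0=0$.*

*Proof.* Choose a smooth even $h_*$ with $h_*'=A/y$ for large $|y|$ and $|h_*''|\le\frac14$. Substituting $h=\frac A4\log t+(h_*+g)(x/t^{1/4})$ gives
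$$-\tfrac14yg'+g''''+(2h_*'g'+g'^2)''=R,\qquad R=O(\langle y\rangle^{-4}).$$
Testing with $g$ yields
$$\tfrac18\int g^2+\int g''^2-\int h_*''g'^2=\int Rg,$$
and the left side is coercive on $H^2$. Galerkin approximation therefore gives an even solution $g\in H^2$.

Next test with $\omega g$, where $\omega$ is a bounded approximation of $(D^2+y^2)^2$, increasing in $|y|$, with $|\omega'|+|\omega''|\le C\omega/D$. The new drift term has a good sign, and the other new terms are absorbed for large $D$. So $y^2g'$ is bounded. ∎

The next proposition is the only place where the hypothesis of Theorem 3.3 is used.

**Proposition 4.6.** *Assume that there is no splitting. If $m$ is small, $F^v$ is global and $\mathcal R(t)=t^{1/4}\|u^v(t)\|_\infty$ tends to zero as $t\to\infty$.*

*Proof.* Consider an even solution on $(0,1]$ with
$$|u|\le\frac C{|x|+t^{1/4}},\qquad\lim_{t\to0}u(t,x)=\frac Ax\quad(x\ne0). \tag{4.4}$$
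Its slope must be that of Lemma 4.5. Otherwise, restarting both solutions at the times $1/n$, with heights normalized to vanish initially at $x=1$, would give a splitting.

Fix $B$ larger than $C\mu_0^{-3/4}$, with $C$ from Proposition 4.4, and larger than $\sup_{A\le\mu_0^{-2}}\|U_A\|_\infty$. Suppose that, along a sequence $m\to0$, $\mathcal R$ reaches $B$ at a first time $t_m$ after $\mu=\mu_0$. Rescale $t_m$ to $1$. The initial slope becomes $A_m\operatorname{sgn}(x)|x|^{-1-m}$ with $A_m=t_m^{-m/4}\le\mu_0^{-2}$, and $\mathcal R(t)\le Bt^{-m}$ for $t\le1$.

Fix $x\ne0$. For $t\le\min(1,cx^4)$, Lemma 7.2 compares the solution near $x$ with the one whose initial slope is cut off at distance $|x|/4$ from the origin. (Apply the lemma from a time $s$ and let $s\to0$.) This shows that a subsequential limit satisfies (4.4). It also shows that the slopes at time $1$ decay at infinity uniformly in $m$. Hence $\|U_A\|_\infty=B$ for some $A\le\mu_0^{-2}$, a contradiction.

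So $\mathcal R\le B$ after $\mu=\mu_0$ when $m$ is small. For such a fixed $m$, the same argument along any sequence of times tending to infinity gives a limit with $A=0$. Its slope vanishes, so $\mathcal R\to0$. ∎

From now on $m$ is fixed.

We also need one solution of the linearized equation. Put $\gamma=\lambda_*-(2-m)\beta<0$ and take
$$\Psi^{\rm app}=t^\gamma\Big(\sum_{j\le n}\mu^jE_j(y)+\sum_{j\le n}\mu^{j+3}\tilde B_j(y/\mu)\Big),\qquad E_0=E .$$
The terms are determined as before. The $E_j$ are Schwartz functions, obtained by inverting $\mathcal L_{\lambda_*+jm\beta}$ with Lemma 4.2(a). Fix $n$ so large that the residual is $O(t)$. Let $W^{\rm app}$ be $t^{(2-m)\beta}\Psi^{\rm app}$, cut off to $|x|\le1$.

By (4.3), the limit $W^v(t)=\lim_{s\to0}S_{2u^v}(t,s)W^{\rm app}(s)$ exists, and its profile differs from $\Psi^{\rm app}$ by $O(t)$ in $L^2(\phi)$ with $k=0$. In particular $W^v\ne0$. By Lemmas 7.1 and 7.2, $W^v$ and its slope are bounded by a power of $1/t$, and they are $O(e^{-c|x|/t^{1/4}})$ for $|x|\ge2$ and small $t$.

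## 5 The memory of the valley

The mode $W^v$ lives at the bottom of the valley at small times. We now modify the data far away so that this mode changes $Q$.

Let $x_l=5Dl$ for $l\in\mathbb Z$. We consider two initial conditions built from the truncated valley $\zeta(x/D)F_0^v(x)$.

- $F_0^{\rm per}$ is the sum of its translates by all the $x_l$.
- $F_0^R$, for $R\gg D$, is the sum of its translates with $|x_l|\le R$, plus $R^2F_0^b(x/R)$. Here $F_0^b\in C_c^\infty$ is small and vanishes on $[-2,2]$.

To solve (2.1) up to a given time $2T$, start at time $s$ with $F^v(s)$ in place of $F_0^v$, patch, and let $s\to0$ along a sequence. We take $R$ to be an integer and use one sequence for all these data. For large $D$, the resulting slope is within $O(e^{-cD/t^{1/4}})$ of $u^v(t,x-x_l)$ for $|x-x_l|\le D/2$, and is $O(1/D)$ elsewhere.

Duhamel's formula gives
$$\|h(T)\|_\infty\le\|e^{-T\partial^4}h_0\|_\infty+C\int_0^T(T-t)^{-1/2}\|u\|_\infty^2\,dt .$$
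By Proposition 4.6 this is small if we choose first $T$ and then $D$ large. Fix them. Lemma 7.3 shows that the solutions are global. Uniformly in $R$, we have $\|u\|_\infty\le Ct^{-1/4-m}$ for $t\le2T$, and $t^{1/4}\|u\|_\infty$ is small afterwards. Thus
$$\|S_{2u}(t,s)\|_{L^p\to L^p}\le C\exp(Cs^{-4m})\,(1+t)^{1/8}. \tag{5.1}$$

The source $(u-u^v)(W^v)'''$ is $O(e^{-c/t^{1/4}-2|x|})$ for small $t$. So on each of these backgrounds, Duhamel's formula gives an exponentially localized solution of the linearized equation that differs from $W^v$ by $O(e^{-c/t^{1/4}})$. Call these solutions $W^{\rm per}$ and $W^R$.

**Lemma 5.1.** *There are $j\ge0$ and a Schwartz function $\alpha$ with $\int\alpha\ne0$ such that $W^{\rm per}(t)=e^{-t\partial^4}\partial^j\alpha+O(e^{-ct})$ in $L^1$ as $t\to\infty$.*

*Proof.* By the energy identity, the periodic slope and its derivatives are $O(e^{-c_1t})$. Write $W=W^{\rm per}$ and $g=-2uW'''$, so that $W_t+W''''=g$.

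Suppose that $\|W(t)\|_2=O(e^{-\lambda t})$ for every $\lambda<\lambda_0$. By (5.1) this holds for $\lambda_0=0$. Interpolate with $\|e^{|x|}W\|_2\le Ce^{Ct}$ and use Lemma 7.1. For every $\lambda<\lambda_0+c_1$ we get some $\theta>0$ with $\|e^{\theta|x|}g\|_2=O(e^{-\lambda t})$. Hence
$$\mathcal A(\xi)=e^{\xi^4}\hat W(1,\xi)+\int_1^\infty e^{t\xi^4}\hat g(t,\xi)\,dt$$
is real analytic for $\xi^4<\lambda_0+c_1$.

Suppose that $\mathcal A$ vanishes near $0$. Then it vanishes on that whole interval, and there $\hat W(t)=-\int_t^\infty e^{(s-t)\xi^4}\hat g\,ds$. Using Duhamel's formula for the remaining frequencies, we can replace $\lambda_0$ by $\lambda_0+c_1$. By induction, $W$ decays faster than any exponential.

This is excluded by the log-convexity argument of [AN67]. For $Z=e^{h/2}W$ the third-order terms cancel, so $\|Z_t+Z''''\|_2\le Ce^{-c_1t}\|Z\|_{H^2}$ from any positive time on. The quotient $\Lambda=\|Z''\|_2^2/\|Z\|_2^2$ then obeys $\Lambda'\le Ce^{-2c_1t}(1+\Lambda)$. So $\Lambda$ is bounded, and $\|Z\|_2\ge ce^{-Ct}$.

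Thus $\mathcal A$ has a zero of finite order $j\ge0$ at the origin. Define $(i\xi)^j\hat\alpha$ to be $\mathcal A$ cut off near $0$. The two integral formulas for $\hat W$ show that the remainder decays exponentially in $H^1(d\xi)$, and hence in $L^1(dx)$. ∎

**Lemma 5.2.** *For every $j$ there is an arbitrarily small $F_0^b$ as above whose solution has a sensitivity $\psi^b$ with $\partial_x^j\psi^b(0,0)\ne0$.*

*Proof.* Since $\frac12\frac d{dt}\int F'^2=-\int u^2+\int hu^2$, small solutions satisfy
$$Q=\int F_0-\frac12\int F_0'^2-\int_0^\infty\!\!\int hu^2 .$$
On the plane $\xi_1+\xi_2+\xi_3=0$ we have $\sum\xi_i^4=\frac12(\sum\xi_i^2)^2$. So the part of $Q$ that is cubic in $h_0$ has symbol
$$-\frac{\sum\xi_i^2}{6\sum\xi_i^4}=-\frac1{3\sum\xi_i^2}.$$
Its kernel is a non-zero multiple of $\log|x+\varpi x_1+\varpi^2x_2|$, where $\varpi=e^{2\pi i/3}$.

For $F_0=\epsilon\varphi$, with $\varphi$ supported in $[-1,1]$, we therefore have, as distributions on $(3,4)$,
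$$\psi(0,x)=1+c\,\epsilon^2\iint\varphi(x_1)\varphi(x_2)\operatorname{Re}\,(x+\varpi x_1+\varpi^2x_2)^{-6}\,dx_1dx_2+O(\epsilon^3),\qquad c\ne0 .$$
If $\varphi$ is close to a Dirac mass, the integral is close to $x^{-6}$. So for small $\epsilon$, $\partial_x^j\psi(0,x)\ne0$ at some $x\in(3,4)$. Translate that point to the origin. ∎

**Lemma 5.3.** *With these choices and $R$ large, the sensitivity $\psi^R$ of $F^R$ satisfies $\int\psi^RW^R\ne0$.*

*Proof.* The integral is constant in time. We evaluate it at $T_R=R^{4-\theta}$, with $\theta>0$ so small that $T_R^{-3/8-j/4}=o(R^{-j})$.

For $t\le T_R$, Lemma 7.2 applies to $u^R-u^{\rm per}$ on $|x|\le R/2$, and to $W^{\rm per}$ on $|x|\ge R/2$. It shows that $(u^R-u^{\rm per})(W^{\rm per})'''$ is $O(e^{-cR/t^{1/4}})$ in $L^1$. By (5.1), $W^R(T_R)-W^{\rm per}(T_R)$ is negligible.

Let $F^b_R$ be the rescaled solution from Lemma 5.2. At time $2T$, $F^R-F^b_R$ is bounded uniformly in $R$. By Lemma 7.3(b), its slope is $O(t^{-5/8})$ at large times. Duhamel's formula and the same lemma give
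$$\|\psi^R(T_R)-\psi^b(R^{-\theta},\cdot/R)\|_\infty\le C\int_{T_R}^\infty t^{-5/8}(t-T_R)^{-3/4}(t/T_R)^{1/8}dt\le CT_R^{-3/8}.$$
By Lemma 5.1, $\|W^{\rm per}(T_R)\|_1\le CT_R^{-j/4}$. Integrating by parts $j$ times, we conclude that
$$\int\psi^RW^R=(-R)^{-j}\Big(\partial_x^j\psi^b(0,0)\int\alpha+o(1)\Big).\qquad∎$$

Fix such an $R$, and write $F=F^R$ and $\psi=\psi^R$.

Let $\zeta_l$ be a partition of unity with $\zeta_l=1$ near the center $x_l$. Given $W$, let $\Psi_l$ be the profile of $\zeta_lW$ in the variables (4.1) centered at $x_l$. Put
$$\|W\|_{t,k}^2=\sum_l\int\phi\Psi_l^2 .$$

On the support of $\zeta_l$, the difference $u-u^v(\cdot-x_l)$ is bounded. In the variables (4.1) it is therefore $O(t^\beta)=O(\mu^{1/m})$, and by interpolation Lemma 4.3 applies to each $\Psi_l$. The commutators with $\zeta_l$ carry a factor $t^\beta$ and are supported where all the weights are comparable. After one integration by parts they are absorbed. So the sum of (4.3) over $l$ holds, with $\frac13$ in place of the damping and dissipation constants $\frac12$.

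Let $X=L^2(\langle x\rangle^{2+m}dx)\subset L^1$. Taking $k=0$, we obtain for small $s$ and $s\le t\le2T$
$$\|S_{2u}(t,s)\|_{X\to X}\le s^{-C},\qquad\Big|\int\psi(s)W\Big|\le C\|W\|_{s,0}\le s^{-C}\|W\|_X . \tag{5.2}$$
By Lemma 5.3, $\int\psi(s)W^{\rm app}(s)$ has a non-zero limit as $s\to0$.

A *bump at $y_i$* is a function $e(y)$ supported in $|y-y_i|\le\mu^{1/2}$, with $\int e=1$, $\|e\|_1\le\mu^{-1/8}$ and $\|e\|_\infty\le\mu^{-2}$.

**Proposition 5.4.** *There are $C_1$ and finitely many points $y_i\ne0$ with the following property. Let $e_{l,i}(t,\cdot)$ be any bumps at $y_i$ depending continuously on $t$. Then there are arbitrarily small $t$, and indices $l,i$, with*
$$\Big|\int\psi(t,x_l+t^\beta y)\,e_{l,i}(t,y)\,dy\Big|\ge t^{C_1}.$$

*Proof.* Let $\Lambda=2|\gamma|+2$ and choose $k$ with $\beta k>2\Lambda$. Since $\phi/\omega\to\infty$ at infinity, the first two terms on the right of (4.3) are at most
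$$-\Lambda\int\phi\Psi^2+C\int_{|y|\le Y}\Psi^2$$
for some $Y$.

Let the $y_i\ne0$ form a fine net of $[-Y,Y]$. By the definition of a bump,
$$\Big|\phi(y_i)\Psi(y_i)-\int\phi e_{l,i}\Psi\Big|\le C\mu^{1/8}\mathcal N^{1/2}.$$
So Poincaré's inequality gives a constant $\Lambda'$ such that
$$C\int_{|y|\le Y}\Psi^2\le\tfrac14\mathcal N+\Lambda'\sum_i\Big(\int\phi e_{l,i}\Psi\Big)^2 .$$

Now solve the linearized equation on $[s,\sqrt s]$, starting from $W^{\rm app}(s)$, with the damping sources $g_l=-\Lambda'\sum_ie_{l,i}\int\phi e_{l,i}\Psi_l$. The solution obeys
$$\|W(t)\|_{t,k}\le Cs^\gamma(s/t)^{\Lambda-1}.$$
By (5.2), $\int\psi W$ at time $\sqrt s$ tends to zero with $s$. At time $s$ it is bounded away from zero. The difference is the time integral of $\psi$ against the sources, whose coefficients are bounded by a fixed power of $1/s$. The claim follows. ∎

## 6 The wave train

Fix $l,i$ and a small time $t_*$, and let $x_*=x_l+t_*^\beta y_i$. After a reflection, the slope $p=u(t_*,x_*)\asymp t_*^{-(1+m)\beta}$ is positive. Put $\eta=\mu(t_*)^{1/100}$.

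In this section $T$ denotes a slow time and $X$ a slow position, except in the norm $\|\cdot\|_X$. Define
$$q(T)=\tfrac83e^{-2T/G}-1,\qquad\mathcal E(T)=\exp\Big(-\int_T^\infty\!\sqrt{q_+}\Big).$$
Given $K_1\ge20$, choose $G$ so that $\mathcal E(0)=\eta^{K_1}$. Thus $G$ is a fixed multiple of $K_1\log(1/\eta)$.

We measure $x-x_*$ in units of $\ell=G/(\eta^2p)$, time in units of $\ell^3/p$, and $F$ in units of $p\ell^3$. The new time runs over $[0,G^3\eta^{-2}]$, which corresponds to an interval $[t_-,t_*]$. A perturbation $W$ of $F$ then solves
$$W_t+\varkappa W''''+2(1+\bar v)W'''+(W''')^2=0,\qquad\varkappa=\eta^2/G . \tag{6.1}$$
Since $\ell/t_*^\beta\asymp G\eta^{98}$, we have $\bar v=O(\eta^{50})$ for $|x|\le2\eta^{-40}$. Its derivatives of order $k\ge1$ are $O(\eta^{90k})$ there.

**Proposition 6.1.** *Let $\delta=\eta^{N_0}$ with $N_0\ge20$, let $J$ be arbitrary, and put $T=\eta^2t$. There are smooth $W^\pm$, supported in $|x|\le\eta^{-3}$, that solve (6.1) up to $O(\eta^J)$ in every $C^k$ and satisfy:*

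*(a) $v^\pm=(W^\pm)'''$ and its derivatives are $O(\eta e^{-T/G}+\eta^{3/2})$.*

*(b) Initially, $W^+-W^-=O(\eta^{K_1})$.*

*(c) At the final time, $W^-=O(\eta^J)$ and $W^+=\delta^2e+O(\eta^J)$ in $C^3$, where $\|e\|_{C^3}\le\eta^{-1}$ and $\int e\ge c>0$.*

*Proof.* We expand in both $\eta$ and $\delta$, in the manner of Grenier [G00]. Put
$$\theta=x+2t,\qquad\vartheta=\eta(x+6t)/\sqrt6,\qquad X=\eta^2(x+6t).$$
We use real finite sums of terms $\delta^k\eta^jw(T,X)e^{in\theta+il\vartheta}$ with $|l|\le k$ and $l\equiv k\pmod2$. The coefficients are required to satisfy two conditions.

- They are supported in $|X|\le CG^3$, and in $|X|\le1$ if $l\ne0$.
- Each derivative is bounded by a power of $G$, times $e^{-T/G}$ if $(n,l)\ne(0,0)$, and times $\mathcal E(T)$ if $k\ge1$.

This class is closed under products. We treat $\bar v$ as $\eta^{50}$ times a function of $(T,X)$.

*Step 1: the leading order.* With $\mathsf D=\eta\partial_\vartheta/\sqrt6+\eta^2\partial_X$, the operator $\partial_t+2\partial_x^3$ acts on the $n$th harmonic in $\theta$ as
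$$2i(n-n^3)+6(1-n^2)\mathsf D+\eta^2\partial_T+6in\mathsf D^2+2\mathsf D^3 . \tag{6.2}$$
The harmonic $n=0$ contributes only $O(\eta^4)$ to the slope. The harmonics $n=2$ and $n=1$ give
$$v=\eta Ae^{i\theta}-\tfrac23\eta^2A^2e^{2i\theta}+\text{c.c.}+\dots,\qquad A_T+iA_{\vartheta\vartheta}+\tfrac43i|A|^2A+A/G=0 . \tag{6.3}$$
We take $A=A_0+\delta A_1+\dots$, where $A_0=\zeta(X)e^{-T/G+i\varphi}$ with $\varphi_T=-\frac43|A_0|^2$ and $\varphi(0)=0$.

Write a solution of the linearization at $A_0$ as $e^{-T/G+i\varphi}(\alpha+i\tilde\alpha)$. On the $l$th harmonic in $\vartheta$,
$$\alpha_T=-l^2\tilde\alpha,\qquad\tilde\alpha_T=\big(l^2-\tfrac83|A_0|^2\big)\alpha .$$
This system is nilpotent for $l=0$ and uniformly oscillatory for $|l|\ge2$. For $|l|=1$ and $|X|\le1$ it reads $\alpha_{TT}=q\alpha$.

In the last case let $\tilde q=\max(|q|,G^{-6})$. The energy $\alpha_T^2+\tilde q\alpha^2$ has logarithmic derivative at most $2\sqrt{q_+}+2G^{-3}+|(\log\tilde q)_T|$. So in all cases the propagator from $T'$ to $T$ is bounded by $G^C\mathcal E(T)/\mathcal E(T')$. Solving the linearized equation with zero initial data therefore preserves our class.

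As the seed we take
$$A_1=A_0\,\zeta(2X)(\alpha-i\alpha_T)\cos\vartheta,\qquad\alpha_{TT}=q\alpha,\quad\alpha(0)=\mathcal E(0),\quad\alpha_T(0)=\sqrt{q(0)}\,\mathcal E(0).$$
Since $q$ decreases, the Riccati equation gives $\alpha_T/\alpha\ge\sqrt q$, and so $\alpha\ge\mathcal E$, as long as $q\ge0$. Near the zero of $q$ we have $\mathcal E\ge\frac12$. Writing $\langle\cdot\rangle_\vartheta$ for the mean over $\vartheta$, we obtain
$$\iint\langle|\partial_\vartheta A_1|^2\rangle_\vartheta\,dT\,dX\ge c . \tag{6.4}$$

*Step 2: higher orders.* We treat the powers of $\delta$ successively. Suppose the residual has order $\eta^j$ in the harmonics $n\ne\pm1$, and order $\eta^{j+1}$ in $n=\pm1$. By (6.2) we remove these terms with the following corrections to $W$.

- For $|n|\ge2$, a correction of order $\eta^j$, found by division.
- For $n=\pm1$, a correction of order $\eta^{j-1}$. After eliminating the second harmonic, it solves the linearized equation of Step 1 with a known source.
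- For $n=0$ and $l\ne0$, a correction of order $\eta^{j-1}$, found by inverting $\partial_\vartheta$.
- For $n=l=0$, a correction of order $\eta^{j-2}$, found by inverting $\partial_T+6\partial_X$.

The last two change the slope only by $O(\eta^{j+2})$, so they do not affect the first two. The residual thus gains one order. In the last item we impose zero *final* data for the coefficient of $\delta^0$, and zero initial data for the other powers.

Truncate at high order. Let $W^+$ be the result and $W^-$ its $\delta^0$ part. Then (a) and (b) hold. At $T=G^3$ all harmonics other than $(0,0)$ are negligible, which gives (c) except for the bound on $\int e$.

*Step 3: the integral of $e$.* For solutions of (6.1) with $\bar v=0$, we have
$$\frac d{dt}\int W=-\int v^2,\qquad\frac d{dt}\int W''^2=-2\varkappa\int v'^2,\qquad\frac d{dt}\int\Big(\frac{v^2}2+\frac{v^3}6\Big)=-\varkappa\int(1+v)v''^2 .$$
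Combining these,
$$\frac d{dt}\Big[\int W+\frac1\varkappa\int\Big(\frac{v^2}2+\frac{v^3}6-W''^2\Big)\Big]=-\int\big[(v+v'')^2+vv''^2\big].$$
Insert the expansion, integrate in time, and take the coefficient of $\delta^2$. Oscillating harmonics contribute negligibly, and the terms with $\bar v$ contribute $o(1)$. The initial value is $o(1)$, because it carries the factor $\mathcal E(0)$. The final value is $\int e+o(1)$.

By (6.3), the means over $\theta$ of $(v+v'')^2$ and $vv''^2$ are, to leading order,
$$\eta^4\big(\tfrac43|A_\vartheta|^2+8|A|^4\big)\qquad\text{and}\qquad-12\eta^4|A|^4 .$$
Let $I_1$ and $I_2$ be the $\delta^2$ coefficients of $\iint\langle|A_\vartheta|^2\rangle_\vartheta$ and $\iint\langle|A|^4\rangle_\vartheta$. Since $dx\,dt=\eta^{-4}dX\,dT$,
$$\int e=4I_2-\tfrac43I_1+o(1).$$

Equation (6.3) also gives
$$\partial_T\big\langle|A_\vartheta|^2-\tfrac23|A|^4\big\rangle_\vartheta=-G^{-1}\big\langle2|A_\vartheta|^2-\tfrac83|A|^4\big\rangle_\vartheta .$$
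The boundary terms again contribute $o(1)$, so $I_2=\frac34I_1+o(1)$. Thus $\int e=\frac53I_1+o(1)$, and $I_1\ge c$ by (6.4). ∎

**Lemma 6.2.** *In the original variables, the propagator of the linearization at $F+W^\pm$ between any two times in $[t_-,t_*]$ is bounded in the norm $\|\cdot\|_X$ by $t_*^{-CK_1}$, with $C$ independent of $J$.*

*Proof.* We work in the variables of (6.1). Lemma 7.1 bounds all the propagators involved by $\exp(\eta^{-9})$, even with exponential weights of rate one. Split the initial value by the cutoff $\zeta(\eta^{20}x)$.

The outer part is $O(\exp(-\eta^{-10}))$ on the support of $W^\pm$ at all times. Up to a negligible error it therefore follows the linearization at $F$, and (5.2) applies.

For the inner part we may likewise cut off $\bar v$ at $|x|\sim\eta^{-40}$. Then $u=1+\bar v+v^\pm$ is close to $1$ everywhere. The second derivative $g$ of the linearized solution solves $g_t+\varkappa g''''+2(ug')''=0$. With the weight $w=u^{1/3}$, the dispersive terms in $g'^2$ cancel, and
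$$\frac12\frac d{dt}\int wg^2+\frac\varkappa2\int wg''^2\le\int\big(\tfrac12w_t+(uw'')'+C\varkappa\eta\big)g^2 .$$

The part of $\frac12w_t+(uw'')'$ that is linear in $u-1$ equals $\frac16(u_t+2u''')$. By the equation and Proposition 6.1(a), the whole bracket is $O(\eta^2e^{-2T/G}+\eta^3)$. Its time integral is $O(G)$, and $e^{CG}$ is a power $\eta^{-CK_1}$.

This bounds $g$ and the time integral of $\|g'\|_2^2$. Duhamel's formula for (2.2) then bounds the solution itself, and Lemma 7.1 provides the initial smoothing. ∎

*Proof of Theorem 3.3.* We return to the original variables and put $\|W\|_Y=\|W\|_X+\|W'''\|_\infty$. By (5.2), Lemmas 7.3 and 7.4, and (2.4), there is a constant $C_2$ with the following property. If $\|W\|_Y\le t_*^{C_2}$, the solution starting from $F(t_*)+W$ is global, is bounded in $L^1$, has slope $O(1/t)$, and satisfies
$$\Big|Q(F+W)-Q(F)-\int\psi(t_*)W\Big|\le t_*^{-C_2}\|W\|_Y^2 . \tag{6.5}$$
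Fix $N_0$ so large that $\delta^2\le t_*^{C_1+C_2+4}$. This choice does not depend on $K_1$.

Given $K_1$, choose $J$ much larger. The function $e$ of Proposition 6.1 now has $\|e\|_Y\le t_*^{-1}$ and $\int e\ge t_*$. After normalization it is a bump at $y_i$, and it depends continuously on $t_*$. By Proposition 5.4 there are arbitrarily small $t_*$, and indices $l,i$, for which $|\int\psi(t_*)e|\ge t_*^{C_1+1}$.

Let $P^\pm$ be the solutions starting at time $t_-$ from $F+W^\pm$, with the negligible tail of $F(t_-)$ cut off outside a fixed compact set. Put $Q^\pm=Q(P^\pm)$. By Lemmas 6.2 and 7.4, $P^\pm$ follow $F+W^\pm$ until $t_*$, up to a power of $t_*$ that grows with $J$. By (6.5),
$$|Q^+-Q^-|\ge\tfrac12\delta^2t_*^{C_1+1}.$$
The same lemmas show that perturbing $P^\pm$ at any time in $[t_-,t_*]$, by a sufficiently high power of $t_*$ in $\|\cdot\|_Y$, preserves the global bounds and changes $Q$ by less than any prescribed power.

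Finally move the time origin to $t_-$ and take $t_*$ as the unit of length. By Lemma 7.1, the slopes and their derivatives are then bounded for $t\le1$. Take $M=t_*^{-C_3}$, with $C_3$ large and *independent of $K_1$*. This gives the gap, the support condition and the bounds in (b), for some $K'$ depending on $K_1$. By Proposition 6.1(b), choosing $K_1$ large gives $\|P^+(0)-P^-(0)\|_1\le M^{-K}$. ∎

## 7 Technical estimates

The kernel of $\partial^ke^{-t\partial^4}$ is bounded by $C_kt^{-(k+1)/4}e^{-2|x|/t^{1/4}}$. If $W$ solves (2.2), then $v=W'''$ solves $v_t+v''''+(av)'''=0$.

**Lemma 7.1.** *(a) Let $W$ solve (2.2) on $[s,t]$ with $|a|\le B$, and let $\omega>0$ satisfy $|\omega'|\le B\omega$. For $k\le3$ and $1\le p\le q\le\infty$,*
$$\|\omega\,\partial^kW(t)\|_q\le Ce^{CB^4(t-s)}(t-s)^{-(k+1/p-1/q)/4}\|\omega W(s)\|_p ,$$
*and $\|\omega W'''(t)\|_p\le Ce^{CB^4(t-s)}\|\omega W'''(s)\|_p$.*

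*(b) An initial slope bounded by $B$ gives a unique solution with slope at most $CB$ for a time $cB^{-4}$, and the solution continues as long as its slope is bounded. If $|u|\le B$ on a time interval, then $|\partial^ku|\le C_kB^{k+1}$ after time $B^{-4}$, and from the start if the data obey such bounds.*

*Proof.* On intervals of length $cB^{-4}$, the Duhamel operator for $W'''$ has norm at most $CB(t-s)^{1/4}\le\frac12$, with or without the time weight $(t-s)^{3/4}$. This gives both bounds on $W'''$ for $p=q$. The other cases follow by inserting these into Duhamel's formula and composing over subintervals. The same contraction, applied to $u$ and its derivatives, gives (b). ∎

**Lemma 7.2.** *Let $W$ solve (2.2) on $(s,T]$, where $s\ge0$, and suppose that for some $B\ge1$*
$$\|a(t)\|_\infty\le Bt^{-1/4}(T/t)^{1/64},\qquad\|W'''(t)\|_\infty\le A(T/t)^q .$$
*Assume one of the following:*

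- *$a$ and $W'''$ are bounded, and $W'''(s)=0$ on $[x-r,x+r]$;*
- *$s=0$, and $W'''=O(\exp(-t^{-1/8}))$ on $[x-r,x+r]$ as $t\to0$.*

*If $r\ge C_qB^4T^{1/4}$, then $|W'''(t,x)|\le Ae^{-cr/t^{1/4}}$.*

*Proof.* By rescaling it suffices to treat $t=T=1$. Let $t_k=2^{-k}$, and choose radii $r_k\le r/2$ with $r_0=0$ and $r_{k+1}-r_k=cr2^{-k/8}$. Let $m_k$ be the supremum of $|W'''(t_k)|$ within distance $r_k$ of $x$. Lemma 7.1, with an exponential weight of rate $2^{k/4}$, gives
$$m_k\le\exp(CB^42^{k/16})\big(m_{k+1}+A2^{q(k+1)}\exp(-cr2^{k/8})\big).$$
Iterate this inequality. Under either assumption the initial term drops out, and the remaining series is at most $Ae^{-c'r}$. ∎

We call the following consequence *patching*. Suppose that on every interval of radius $r$, a bounded initial slope agrees with that of some model solution obeying the bound imposed on $a$. If $r\ge CB^4T^{1/4}$, the solution exists up to time $T$. At the center of each interval, its slope differs from that of the model by at most $CBT^{-1/4}e^{-cr/t^{1/4}}$. Indeed, the lemma gives this estimate as long as the solution obeys the bound with $2B$, and the estimate improves that bound.

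**Lemma 7.3.** *(a) If $\|h(T)\|_\infty\le\epsilon$ is small, the solution is global and $\|u(t)\|_\infty\le C\epsilon t^{-1/4}$ for $t\ge2T$.*

*(b) If $t^{1/4}\|a(t)\|_\infty$ is small for $t\ge s>0$, then for $1\le p\le\infty$*
$$\|S_a(t,s)W\|_p+(t-s)^{3/4}\|\partial^3S_a(t,s)W\|_p\le C(t/s)^{1/8}\|W\|_p .$$

*(c) If in (a) also $F(T)\in L^1\cap L^\infty$, then for $t\ge2T$ we have $\|F\|_1\le C$, $\|u\|_\infty\le C/t$ and $\|u\|_2^2\le Ct^{-7/4}$. The same bounds hold, with the natural homogeneity, for linearized solutions and for differences of two such solutions.*

*Proof.* Part (a) is the fixed point argument of [BR12], based on $\int_0^t(t-r)^{-3/4}r^{-1/2}dr=Ct^{-1/4}$. Part (b) follows from Duhamel's formula and
$$\int_s^t(t-r)^{-3/4}r^{-1/4}(r-s)^{-3/4}(r/s)^{1/8}dr\le C(t-s)^{-3/4}(t/s)^{1/8}.$$
For (c), note that $F$ solves (2.2) with $a=u$, so (b) gives $\|u\|_\infty=O(t^{-5/8})$. For such coefficients, (b) makes $\|aW'''\|_p$ integrable in time, so the propagator is uniformly bounded. Lemma 7.1 on $[t/2,t]$ gives the rest. ∎

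**Lemma 7.4.** *On a time interval of bounded length, let $\bar F$ have slope $|\bar u|\le B$, with $B$ large, and let $S_{2\bar u}$ be bounded by $B$ in the norm $\|\cdot\|_X$. Suppose that $\bar F$ solves (2.1) up to an error of size $\epsilon\le B^{-C}$ in $\|\cdot\|_X$ and in $L^\infty$. If initially $\|F-\bar F\|_Y\le\epsilon$, then the solution $F$ exists on the whole interval, and $W=F-\bar F$ satisfies*
$$\sup_t\|W\|_Y+\int\|W'''\|_X\,dt\le B^{C'}\epsilon .$$

*Proof.* As long as $\|W'''\|_\infty\le1$, Lemma 7.1 on intervals of length $B^{-4}$ gives
$$\sup_t\|W'''\|_\infty+\int\|W'''\|_X\,dt\le B^{C_0}\big(\epsilon+\sup_t\|W\|_X\big).$$
Duhamel's formula gives
$$\sup_t\|W\|_X\le CB\epsilon+B\sup_t\|W'''\|_\infty\int\|W'''\|_X\,dt .$$
For $\epsilon\le B^{-C}$ with $C$ large, these two inequalities close by continuity. ∎
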